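\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\bff}{\mathbf f}
\newcommand{\bfg}{\mathbf g}
\newcommand{\bfF}{\mathbf F}

\begin{document}

\title[Pointwise convergence of weighted polynomial averages]{Pointwise convergence of weighted polynomial multiple ergodic averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a bounded function on an ergodic system. Chu proved that almost every sequence $\phi(S^ny)$ is a universally good weight for the mean convergence of polynomial multiple ergodic averages. We prove that, when the polynomials have distinct degrees, the weighted averages converge almost everywhere in every system. This is a common extension of Bourgain's return times theorem and of the pointwise theorem of Kosz, Mirek, Peluse, Wan and Wright for one transformation.
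\end{abstract}

\maketitle

\section{Introduction}

By Bourgain's return times theorem \cite{B1}, the values of a bounded function along almost any orbit of an ergodic system form a good weight for the pointwise ergodic theorem in all other systems. For multiple averages these weights have mostly been studied in the mean. Host and Kra \cite{HK} proved $L^2$ convergence along arithmetic progressions and Chu \cite{Chu} proved it along arbitrary polynomials; see \cite{AM,EZ,FH} for later extensions. For polynomials of distinct degrees we replace the mean convergence in Chu's theorem by convergence almost everywhere.

\begin{theorem}\label{main}
Let $(Y,\nu,S)$ be an ergodic system and $\phi\in L^\infty(\nu)$. Almost every $y\in Y$ has the following property. For every system $(X,\mu,T)$, every $r\geq1$, all $p_1,\dots,p_r\in\Z[n]$ of pairwise distinct degrees and all $f_1,\dots,f_r\in L^\infty(\mu)$, the averages
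\[
\frac1N\sum_{n=0}^{N-1}\phi(S^ny)\,f_1(T^{p_1(n)}x)\cdots f_r(T^{p_r(n)}x)
\]
converge for $\mu$-almost every $x$.
\end{theorem}

A \emph{system} is a probability space with an invertible measure preserving map. The theorem extends to $\phi\in L^1(\nu)$ by truncating $\phi$ and applying the ergodic theorem to the remainder.

The case $r=1$, $p_1(n)=n$ is the return times theorem. The case $\phi=1$ is due to Bourgain \cite{B1} for $r=1$, to Krause, Mirek and Tao \cite{KMT} for $r=2$ and $p_1(n)=n$, and to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} in general. We use the results of the last paper. Pointwise theorems for weighted polynomial averages were obtained by Ter\"av\"ainen \cite{Ter}, for the M\"obius function and other weights whose uniformity norms decay fast enough, and by Mirek, Wan and Wright \cite{MWW} for the primes. The weights $\phi(S^ny)$ come with no rate of decay. In the return times theorems of Rudolph \cite{Ru} and Zorin-Kranich \cite{ZK}, the last system carries just one function. To our knowledge Theorem \ref{main} is new already for the pair $(n,n^2)$.

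\begin{remark}
The essential point is that $X$ may depend on $y$. Take $S(u,v)=(u+\alpha,v+2u+\alpha)$ on $\T^2$ and $\phi(u,v)=e(v)$, where $e(t)=e^{2\pi it}$. The weight is $e(v+2un+\alpha n^2)$. For a fixed system $X$ and fixed functions, the averages tend to $0$ in $L^2(\nu\times\mu)$. But for each $y=(u,v)$, the rotation by $(2u,\alpha)$ gives averages along $(n,n^2)$ of constant modulus $1$. So the product system does not see the resonances that have to be controlled.
\end{remark}

\begin{remark}
One would like to remove the assumption on the degrees, which is absent from \cite{Chu}. We do not achieve this. Already for $\phi=1$ it is the Furstenberg--Bergelson--Leibman conjecture for one transformation; see \cite{KMPWW}.
\end{remark}

We set up some notation. Absorbing constant terms in the $f_i$ and inserting functions equal to $1$, we assume from now on that the polynomials are $p_1,\dots,p_d$, with $\deg p_i=i$ and $p_i(0)=0$. For a sequence $w$ and $\bff=(f_1,\dots,f_d)$ put
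\[
\cA_N(w;\bff)=\E_{0\le n<N}\,w(n)\prod_{i=1}^dT^{p_i(n)}f_i ,
\]
where $\E$ denotes an average. Fix $\kappa\in[1/16,1/8]$, and write $N_k=\lfloor\kappa2^k\rfloor$ and $A_k=\cA_{N_k}$. We call the integers $k\geq4$ \emph{scales}. For $\theta\in\R^d$ the sequence
\[
e_\theta(n)=e\Bigl(-\sum_{i=1}^d\theta_ip_i(n)\Bigr)
\]
is called a \emph{phase}. Every $e(P(n))$ with $P$ real and $\deg P\le d$ is a constant multiple of a phase. Finally,
\[
V^r(z_k)=\sup_k|z_k|+\sup_{k_1<k_2<\cdots}\Bigl(\sum_j|z_{k_{j+1}}-z_{k_j}|^r\Bigr)^{1/r}.
\]

Theorem \ref{main} rests on two results. The first, which occupies the rest of the paper, replaces the weight by boundedly many phases, simultaneously at all scales and in all systems.

\begin{theorem}[Approximation by phases]\label{approx}
Let $(Y,\nu,S)$ be a system and $|\phi|\le1$. The scales can be covered by two sets such that, if $\cK$ is either of them, then for almost every $y$ and every $\varepsilon>0$ there is an integer $m$ with the following property. Put $a(n)=\phi(S^ny)$. For every $K$ there are sequences $g_k$, $k\in\cK\cap[m,K]$, such that:
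\begin{enumerate}
\item each $g_k$ is a linear combination of at most $m$ phases, with coefficients of modulus at most $1$;
\item the map $k\mapsto g_k$ changes value at most $m$ times;
\item $\mu\{\max_k|A_k(a-g_k;\bff)|>\varepsilon\}\le\varepsilon$ for every system $(X,\mu,T)$ and all $\bff$ with $|f_i|\le1$.
\end{enumerate}
\end{theorem}

The second is known.

\begin{theorem}[Variational inequality {\cite[Theorem 1.12]{KMPWW}}]\label{var}
If $|f_i|\le1$, then $\|V^3(A_k(e_\theta;\bff))\|_1\le C$, where $C$ does not depend on $\theta$, on $\bff$ or on the system.
\end{theorem}

This is stated in \cite{KMPWW} for $\theta=0$. The general case follows by passing to the product of $X$ with the rotation by $\theta$ on $\T^d$, and to the functions $f_i(x)e(-z_i)$. We refer to this device as \emph{adjoining a rotation}.

\begin{proof}[Proof of Theorem \ref{main} from Theorems \ref{approx} and \ref{var}]
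Assume $|\phi|,|f_i|\le1$. By Theorem \ref{var}, $\|V^3(A_k(g_k;\bff))\|_1\le Cm^2$. Hence, outside a set of measure $2\varepsilon$, the number of successive jumps larger than $3\varepsilon$ of $A_k(a;\bff)$, $k\in\cK\cap[m,K]$, is bounded independently of $K$. Let $K\to\infty$ and then $\varepsilon\to0$. It follows that $A_k(a;\bff)$ converges almost everywhere along $\cK$, if $\cK$ is infinite. By \cite[Theorem 1.1]{Chu} we may assume that $\cA_N(a;\bff)$ converges in $L^2(\mu)$, so the limit depends neither on $\cK$ nor on $\kappa$. We apply this to the countably many families of polynomials and rational $\kappa$. Since $|\cA_N-\cA_{N'}|\le2|N-N'|/N$, the whole sequence converges.
\end{proof}

To prove Theorem \ref{approx} we select phases greedily, from large scales to small ones, in the spirit of \cite{B2,DLTT}. Two observations make the resulting list manageable. At a typical point of the orbit, the linear coefficient of a phase in the list essentially determines the other coefficients. Moreover, although being close modulo rationals of small denominator is not a transitive relation, a few random sublists provide well separated centers for all the phases. Near each center we use the Rademacher--Menshov argument of \cite{KMT}, and we add up the centers by orthogonality, as in Bourgain's multi-frequency inequality \cite{B1}.

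\section{Proof of Theorem \ref{approx}}

\subsection{}
The positive constants $C$, $c$, and those implied by $\lesssim$, depend only on the polynomials and may change from line to line. The letter $Q$ denotes a large parameter, and $U\lessapprox V$ means $U\le Q^{o(1)}V$ as $Q\to\infty$. The leading coefficient of $p_i$ is $p_i^*$.

For a finite interval $I\subset\Z$ put $\langle v,w\rangle_I=\E_{n\in I}v(n)\overline{w(n)}$, let $\|w\|_I$ be the associated norm, and let $\|w\|_{u(I)}=\sup_\theta|\langle w,e_\theta\rangle_I|$. For periodic sequences, $\E_n$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_p$ refer to the mean over a period. For periodic $\alpha$ and $\bfF=(F_1,\dots,F_d)$ put
\[
\Lambda(\alpha;\bfF)(u)=\E_n\,\alpha(n)\prod_{i=1}^dF_i(u+p_i(n)).
\]

Let $\cR_Q\subset\T$ be the set of rationals with denominator at most $Q$, so that $|\cR_Q|\le Q^2$. We call $\theta\in\R^d$ \emph{$(Q,k)$-small} if some integer $1\le q\le Q$ satisfies $\|q\theta_i\|_\T\le Q2^{-ik}$ for all $i$. For a real number we use the same definition with $d=1$. Smallness persists when $Q$ increases or $k$ decreases. The sum of a $(Q,k)$-small vector and a $(Q',k)$-small vector is $(2QQ',k)$-small.

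A bounded Borel function of $\zeta\in\T$ acts on $L^2(\mu)$ as a multiplier by the spectral theorem, with $e(\zeta)$ acting as $T$. A function on $\R$ with short support is regarded as a function on $\T$. We write $\cM$ for the two-sided ergodic maximal operator, and
\[
[G]=\int\min(|G|,1)\,d\mu .
\]
This quantity is subadditive, and $[G]^2\le[G^2]\le[G]\le\|G\|_1$.

\subsection{}
We use four known results.

\smallskip\noindent
\emph{Weyl's inequality} \cite[Proposition 4.3]{GT}. If $Q\geq2$, $\deg P\le d$ and $|\E_{n\in U}e(P(n))|\geq1/Q$ on an interval $U$, then for some $1\le q\le Q^C$ the polynomial $qP$ is the sum of an element of $\Z[n]$ and a polynomial bounded by $Q^C$ on the convex hull of $U$. Comparing coefficients, we find that for $U\subset[-2^k,2^k]$ with $|U|\geq2^k/Q$, and $\gamma\in\cR_Q$,
\begin{equation}\label{weyl}
|\E_{n\in U}\,e_\theta(n)e(\gamma n)|\geq1/Q\quad\Longrightarrow\quad\theta\text{ is $(Q^C,k)$-small}.
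\end{equation}

\smallskip\noindent
\emph{The multilinear Weyl inequality} \cite[Theorem 6.1]{KMPWW}. Let $1<q_j<\infty$ and $1/q=\sum1/q_j\le1$. If, for some $i$, the function $f_i$ has no spectrum within $QN^{-i}$ of $\cR_Q$, then
\begin{equation}\label{mweyl}
\|\cA_N(1;\bff)\|_q\lesssim(Q^{-c}+N^{-c})\prod_j\|f_j\|_{q_j}.
\end{equation}
The constants depend on the $q_j$, which for us are always $2$ or $4d$. (The form for averages over $N/2<n\le N$ implies this one by summing over dyadic ranges.)

\smallskip\noindent
\emph{The Ionescu--Wainger theorem for $\cR_Q$} \cite[Theorem 3.3]{KMPWW}, \cite[Theorem 1.9]{KMSZ}. Fix an even integer $p$. If a smooth function $m$ is supported in $[-Q^{-2p},Q^{-2p}]$ and has multiplier norm at most $1$ on $L^p(\R)$, then $\sum_{\beta\in\cR_Q}m(\zeta-\beta)$ has norm $\lessapprox1$ on $L^p(\mu)$.

\smallskip\noindent
\emph{The large sieve} \cite{MV}. If $\Xi\subset\T$ is $2/H$-separated, then
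\[
\tfrac12\sum_{\xi\in\Xi}|c_\xi|^2\le\E_{0\le u<H}\Bigl|\sum_{\xi\in\Xi}c_\xi e(\xi u)\Bigr|^2\le2\sum_{\xi\in\Xi}|c_\xi|^2 .
\]

The second and third results are proved for integer lattices. They pass to all systems, and to the shift on $\Z$, by Calder\'on transference. To preserve the spectral hypothesis, one cuts off the orbits by slowly varying functions with compactly supported Fourier transform.

\subsection{}
We begin with an estimate at one scale. For bounded weights, part (i) below is \cite[Theorem 4.1]{Ter}. Our weights are bounded only in mean square, so we give a proof. As in \cite{Chu}, it passes to the Cartesian square.

\begin{lemma}\label{single}
\textup{(i)} If $\|w\|_{[0,N)}\lesssim1$, $\|w\|_{u([0,N))}\le\lambda$ and $|f_i|\le1$, then $\|\cA_N(w;\bff)\|_1\lesssim(\lambda+1/N)^c$.

\textup{(ii)} Let $\alpha,F_1,\dots,F_d$ be periodic, with $\|\alpha\|_2\lesssim1$. Suppose that $|\langle\alpha,e_\beta\rangle|\le\lambda$ whenever each $\beta_i$ is a frequency of $F_i$. Then
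\[
\|\Lambda(\alpha;\bfF)\|_2\lesssim\lambda^c\|F_1\|_2\prod_{i\geq2}\|F_i\|_{4d}.
\]
\end{lemma}

\begin{proof}
Suppose first that $\|g_i\|_2\lesssim1$, that $\|g_j\|_{4d}\lesssim1$ for $j\neq i$, and that the spectral measure of $g_i$ gives mass $O(\sigma)$ to each arc of length $N^{-i}$. Duality and the Cauchy--Schwarz inequality in $n$ give
\[
\|\cA_N(w;\bfg)\|_1^2\lesssim\|\cA_N(1;(g_j\otimes\bar g_j)_j)\|_{L^1(\mu\times\mu)}.
\]
The spectral measure of $g_i\otimes\bar g_i$ is a convolution, so it too gives mass $O(\sigma)$ to such arcs. The part of this function with spectrum within $2QN^{-i}$ of $\cR_Q$ therefore has norm $O((\sigma Q^3)^{1/2})$. Apply H\"older's inequality to that part and \eqref{mweyl} to the rest, with $Q=\sigma^{-1/6}$. We get
\begin{equation}\label{light}
\|\cA_N(w;\bfg)\|_1\lesssim(\sigma+1/N)^c .
\end{equation}

(i) Split $f_i$ by a smooth partition of unity on $\T$ into pieces with spectra in arcs of length $O(N^{-i})$. The pieces are bounded. Call a piece \emph{heavy} if its squared $L^2$ norm exceeds $\sigma_i$. There are $O(1/\sigma_i)$ heavy pieces, and \eqref{light} applies to the sum of the others.

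If $g$ is a piece with arc centered at $\xi$, then $v\mapsto e(-\xi v)T^vg$ extends to a smooth $L^\infty$-valued function on $\R$ whose $h$th derivative is $O_h(N^{-ih})$. Cut it off smoothly and expand in a Fourier series. This gives $T^vg=\sum_le(\xi_lv)g_l$ for $|v|\le CN^i$, with $\sum\|g_l\|_\infty\lesssim1$. So an average of $d$ pieces is $O(\lambda)$. Decomposing $f_1,\dots,f_d$ in this order, we obtain
\[
\|\cA_N(w;\bff)\|_1\lesssim\sum_{i=1}^d\frac{(\sigma_i+1/N)^c}{\sigma_1\cdots\sigma_{i-1}}+\frac\lambda{\sigma_1\cdots\sigma_d}.
\]
Take $\sigma_i=(\lambda+1/N)^{\vartheta^{d+1-i}}$ with $\vartheta>0$ a small constant.

(ii) Normalize the $F_i$ and run the same argument on a finite cyclic group, with $N\to\infty$. The pieces are now the terms of the Fourier expansions. Since $F_1$ is decomposed first and its pieces are bounded, only its $L^2$ norm is used. We get $\|\Lambda(\alpha;\bfF)\|_1\lesssim\lambda^c$. As $p_1$ is linear,
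\begin{equation}\label{cs}
|\Lambda(\alpha;\bfF)(u)|^2\lesssim\|F_1\|_2^2\ \E_n|\alpha(n)|^2\prod_{i\geq2}|F_i(u+p_i(n))|^2 .
\end{equation}
The inequalities of Minkowski and H\"older now give $\|\Lambda(\alpha;\bfF)\|_4\lesssim1$. Interpolate between the two bounds.
\end{proof}

Let $I\supset[0,N_k)$ be an interval of length $2^k$. The indicator of $[0,N_k)$ is within $\lambda^{1/2}$, in $\|\cdot\|_I$, of a trigonometric polynomial whose coefficients have $\ell^1$ norm $O(\log(2+1/\lambda))$. Hence part (i) gives, for $|f_i|\le1$,
\begin{equation}\label{one}
\|w\|_I\lesssim1,\quad\|w\|_{u(I)}\le\lambda\quad\Longrightarrow\quad\|A_k(w;\bff)\|_1\lesssim(\lambda+2^{-k})^c .
\end{equation}

\subsection{}
Next we state two maximal inequalities. Their proofs are postponed to Sections \ref{sflat} and \ref{smajor}. They involve large constants $C_0,C_1,C_2$, which depend only on the polynomials and are chosen in this order.

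Fix a smooth even function $\chi\colon\R\to[0,1]$, equal to $1$ on $[-1/2,1/2]$ and supported in $[-1,1]$. Given $Q$, put
\[
L=Q^{C_0},\qquad B=\lceil C_1\log_2Q\rceil,\qquad k_*(Q)=(\log Q)^{3/2}.
\]
We only consider $k\geq k_*(Q)$. Then $2^k$ exceeds any fixed power of $Q$ once $Q$ is large, and we use this without comment. For $\tau\in\R^d$, let $\Pi^Q_{\tau,k}\bff$ be obtained by applying to each $f_i$ the multiplier
\[
\sum_{\beta\in\cR_Q}\chi\bigl(2^{ik}(\zeta-\tau_i-\beta)/L\bigr).
\]
The \emph{windows} of an interval of length $2^k$ are its $2^B$ equal parts. For a sequence $w$ and a window $U$, define the periodic sequence
\[
\alpha_{\tau,U}[w](n)=\sum_{\gamma\in\cR_{Q^d}}\langle w,e_\tau\,e(\gamma\,\cdot)\rangle_U\ e(\gamma n).
\]
If $\beta\in(\cR_Q)^d$, then $e_\beta$ has period at most $Q^d$, and so
\begin{equation}\label{coef}
\langle\alpha_{\tau,U}[w],e_\beta\rangle=\langle w,e_{\tau+\beta}\rangle_U .
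\end{equation}

\begin{theorem}\label{flat}
Let $J$ be a set of scales with minimum $k_0\geq k_*(Q)$. For $k\in J$ let $w_k$ be a sequence bounded by $Q$ on an interval $I_k\supset[0,N_k)$ of length $2^k$. Let $\cF\subset\R^d$ have at most $Q$ elements, and suppose that $\sum_i(\tau_i-\tau_i')$ is not $(Q^{C_2},k_0)$-small for distinct $\tau,\tau'\in\cF$. Let $\bff_\tau=(f_{1,\tau},f_2,\dots,f_d)$, where $\sum_\tau\|f_{1,\tau}\|_2^2\le1$ and $\|f_i\|_p\lessapprox1$ for $i\geq2$ and every fixed $p<\infty$.

Suppose that $J$ is a union of $R\le Q$ classes, and that for each class there are trigonometric polynomials $\alpha_\tau$, with frequencies in $\cR_{Q^d}$ and $\|\alpha_\tau\|_2\lesssim1$, such that:
\begin{itemize}
\item[(a)] $\E_U\sum_\tau\|\alpha_{\tau,U}[w_k]-\alpha_\tau\|_2^2\le\epsilon^2$ for all $k$ in the class, where $U$ runs over the windows of $I_k$;
\item[(b)] $|\langle\alpha_\tau,e_\beta\rangle|\le\lambda$ for every $\beta\in(\cR_Q)^d$ such that, for each $i$, the $i$th entry of $\bff_\tau$ has spectrum within $L2^{-ik_0}$ of $\tau_i+\beta_i$.
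\end{itemize}
Then
\[
\Bigl[\sup_{k\in J}\Bigl|\sum_{\tau\in\cF}A_k(w_k;\Pi^Q_{\tau,k}\bff_\tau)\Bigr|^2\Bigr]\lessapprox(R\lambda^c+\epsilon^2)\sum_{\tau\in\cF}\|f_{1,\tau}\|_2^2+Q^{-1}.
\]
\end{theorem}

\begin{theorem}\label{major}
Let $\|f_1\|_2\le1$, let $|f_i|\le1$ for $i\geq2$, and let $\theta,\tau\in\R^d$. If $Q^2\le Q'\le Q^D$, then
\begin{gather}
\Bigl[\sup_{k\geq k_*(Q')}\bigl|A_k(e_\theta;\Pi^{Q'}_{\tau,k}\bff)-A_k(e_\theta;\Pi^Q_{\theta,k}\Pi^{Q'}_{\tau,k}\bff)\bigr|\Bigr]\lesssim_DQ^{-c},\label{maj1}\\
\Bigl[\sup_{k\geq k_*(Q)}\bigl|A_k(e_\theta;\bff)-A_k(e_\theta;\Pi^Q_{\theta,k}\bff)\bigr|\Bigr]\lesssim Q^{-c},\label{maj2}
\end{gather}
with $c$ independent of $D$.
\end{theorem}

\subsection{}\label{greedy}
We now construct the approximations to the weight. Let $\omega$ be a Haar distributed $2$-adic integer. The \emph{dyadic intervals} of length $2^k$ are the intervals of that length whose first point is congruent to $\omega$ modulo $2^k$. Let $I_k$ be the one containing $0$, and put
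\[
\cK=\cK(\omega)=\{k:[0,N_k)\subset I_k\}.
\]
The $2$-adic number $1/3$ is congruent modulo $2^k$ to an integer within $1$ of $2^k/3$ or of $2^{k+1}/3$. Therefore $\cK(\omega)$ and $\cK(\omega+1/3)$ together contain all scales.

Fix $K$. Since $\nu$ is invariant, the position of $0$ in $I_K$ is uniform and independent of the word that $a$ spells on $I_K$. To estimate probabilities we may thus regard $I_K$ and $a$ as fixed, and the origin as a uniformly random point $z\in I_K$.

We shall use the following construction twice. Let $\psi$ be a sequence on a dyadic interval $I^*$, let $B\geq0$ be an integer and let $\rho>0$. Suppose that each dyadic $I\subset I^*$ with $|I|\geq2^B$ carries a finite list of sequences $v_j$, extending the list of its parent. Consider the sums $h=\sum c_jv_j$ in which each $c_j$ is constant on each of the $2^B$ equal parts $U$ of $I$. Let $h_I$ be the one that minimizes
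\[
\|\psi-h\|_I^2+\rho\sum_j\|c_j\|_I^2,
\]
and let $\Phi(I)$ be the minimum. Then
\begin{equation}\label{normal}
\Phi(I)\le\|\psi\|_I^2,\qquad\langle\psi-h_I,v_j\rangle_U=\rho\,c_j|_U .
\end{equation}
The restriction of $h_I$ to a dyadic $I'\subset I$ is admissible for $I'$. By Pythagoras' theorem, every partition of $I$ into dyadic intervals $I'$ satisfies
\begin{equation}\label{energy}
\sum_{I'}|I'|\bigl(\Phi(I')+\|h_I-h_{I'}\|_{I'}^2\bigr)\le|I|\Phi(I).
\end{equation}
Divide the scales into \emph{$\epsilon$-blocks} as follows. Go downwards from the scale of $I^*$, and start a new block at $k$ if $\|h_{I_k}-h_{I_\sigma}\|_{I_k}>\epsilon$, where $\sigma$ is the top scale of the current block. Summing \eqref{energy} over these stopping intervals shows that, for $z$ uniform in $I^*$,
\begin{equation}\label{blocks}
\text{the expected number of $\epsilon$-blocks is at most }1+\epsilon^{-2}\|\psi\|_{I^*}^2 .
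\end{equation}

For each $\ell\geq1$ we apply this with $I^*=I_K$, $\psi=a$, $B=0$ and $\rho=1$. On each $I$ we start from the list of the parent, or from the empty list if $I=I_K$. As long as $|\langle a-h_I,e(P)\rangle_I|>2^{-\ell}$ for some $P$ of degree at most $d$, we append $e(P)$ and recompute $h_I$. Repetitions are allowed. To make the choice measurable, we take the first suitable $P$ in an enumeration of the polynomials with rational coefficients. Each addition lowers $\Phi(I)$ by at least $2^{-2\ell-1}$. By \eqref{energy}, the expected total number of additions on the intervals containing $z$ is at most $2^{2\ell+1}$.

Write $g_k^\ell=h_{I_k}$. Its coefficients have modulus at most $1$, and
\begin{equation}\label{unif}
\|a-g_k^\ell\|_{I_k}\le1,\qquad\|a-g_k^\ell\|_{u(I_k)}\le2^{-\ell}.
\end{equation}

\begin{proposition}\label{level}
For all $K$ and $\ell$, the following holds outside an event of probability $O(2^{-c\ell})$. For every system and all $\bff$ with $|f_i|\le1$,
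\[
\Bigl[\max_{k\in\cK,\ \ell^2\le k\le K}|A_k(g_k^{\ell+1}-g_k^\ell;\bff)|\Bigr]\lesssim2^{-c\ell}.
\]
\end{proposition}

The event may involve auxiliary random choices, independent of $(y,\omega)$.

\begin{proof}[Proof of Theorem \ref{approx} from Proposition \ref{level}]
By Markov's inequality we may enlarge the exceptional event so that, outside it, the lists for $g_k^\ell$ have length at most $2^{3\ell}$ and there are at most $2^{3\ell}$ of the corresponding $2^{-\ell}$-blocks. For each $K$, with probability $1-O(2^{-c\ell_0})$ no $\ell\geq\ell_0$ is exceptional. By Fatou's lemma, almost surely this happens for infinitely many $K$, for every large $\ell_0$. It is enough to treat these $K$.

For $k\geq\ell_0^2$ put $\ell(k)=\lfloor\sqrt k\rfloor$ and write
\[
a-g_k^{\ell_0}=\sum_{\ell_0\le\ell<\ell(k)}(g_k^{\ell+1}-g_k^\ell)+(a-g_k^{\ell(k)}).
\]
By \eqref{one} and \eqref{unif}, the last term contributes $O(2^{-c\sqrt k})$ in $L^1$. Together with the proposition this gives $[\max_k|A_k(a-g_k^{\ell_0};\bff)|]\lesssim2^{-c\ell_0}$. Let $g_k=g_\sigma^{\ell_0}$, where $\sigma$ is the top of the $2^{-\ell_0}$-block of $k$. Then $|A_k(g_k^{\ell_0}-g_k;\bff)|\lesssim2^{-\ell_0}$ pointwise. So $m=2^{3\ell_0}$ works when $\ell_0$ is large. Finally, by Fubini's theorem we can fix $\omega$ so that the conclusion holds for almost every $y$, both for $\cK(\omega)$ and for $\cK(\omega+1/3)$.
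\end{proof}

\subsection{}
The rest of this section proves Proposition \ref{level}. We may assume that $\ell$ is large. Put $M=2^\ell$ and $b_k=g_k^{\ell+1}-g_k^\ell$. All scales lie in $[\ell^2,K]$.

Merge the lists of levels $\ell$ and $\ell+1$ on the intervals containing $z$, in order of appearance, into $e(P_1),e(P_2),\dots$. Outside an event of probability $O(1/M)$ there are at most $M^3$ entries. Let $\Theta_k$ be the set of indices present on $I_k$; it grows as $k$ decreases. With the origin at $z$, each $e(P_j)$ is a multiple of a phase $e_{\theta_j}$, and
\begin{equation}\label{bk}
b_k=\sum_{j\in\Theta_k}c_{k,j}e_{\theta_j},\quad|c_{k,j}|\le1,\qquad\|b_k\|_{I_k}\le2,\qquad\|b_k\|_{u(I_k)}\le2/M .
\end{equation}

Let $\eta>0$ be a small constant, to be fixed at the end, and let $s_0=\lceil3/\eta\rceil$. We use parameters
\[
M<Q_0<Q_1<Q_1'<Q_1''<Q_2<Q_2'<Q_2''<\dots<Q_{s_0+1},
\]
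each a sufficiently large fixed power of the preceding one. They are all fixed powers of $M$, so $\lessapprox$ has the same meaning for each of them, and $\ell^2\geq k_*(Q_{s_0+1})$.

\begin{lemma}\label{graph}
Let $Q\geq M^7$ be a fixed power of $M$. Outside an event of probability $O(1/M)$, the following holds for all $k$ and all $j,j'\in\Theta_k$, with $\delta=\theta_j-\theta_{j'}$. If $\delta_1$ or $\sum_i\delta_i$ is $(Q,k)$-small, then $\delta$ is $(Q^C,k)$-small.
\end{lemma}

\begin{proof}
Fix $j<j'\le M^3$ and condition on the interval $I$ on which $j'$ is appended. Then $P=P_{j'}-P_j$ is fixed and $z$ is uniform in $I$. Only scales with $2^k\le|I|$ are relevant. We have
\[
\sum_i\delta_i(z)p_i(n)=P(z+n)-P(z).
\]
So $\delta_i$ is a rational combination of the derivatives $P^{(h)}$, $h\geq i$, in which $P^{(i)}$ has a nonzero coefficient. Let $\sigma$ be $\delta_1$ or $\sum_i\delta_i$. In both cases $P'$ occurs in $\sigma$ with a nonzero coefficient. Inverting a triangular system, we see that $\delta_i$ is a combination of the $\sigma^{(h)}$, $h\geq i-1$, with rational coefficients that depend only on $p_1,\dots,p_d$.

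Let $Z_k$ be the set of $z\in I$ for which $\sigma(z)$ is $(Q,k)$-small. These sets decrease with $k$. So the union of those of density less than $1/Q$ has density less than $1/Q$, and we discard it. Over all pairs $j,j'$ this costs $O(M^6/Q)$.

Suppose that $Z_k$ has density at least $1/Q$. Then one $q\le Q$ satisfies $\|q\sigma(z)\|_\T\le Q2^{-k}$ on a set of density $Q^{-2}$. By the Erd\H os--Tur\'an inequality and Weyl's inequality, there is a multiple $q'\le Q^C$ of $q$ such that $q'\sigma=\sigma_0+\sigma_1$, with $\sigma_0\in\Z[z]$ and $|\sigma_1|\le Q^C$ on $I$. After moving an integer from $\sigma_1$ to $\sigma_0$, we have $|\sigma_1|\le Q^C2^{-k}$ on a set of density $Q^{-C}$. Lagrange interpolation at $d$ points of this set that are $Q^{-C}|I|$ apart gives $|\sigma_1^{(h)}|\le Q^C2^{-k}|I|^{-h}$ on $I$. Hence $\|q'\sigma^{(h)}(z)\|_\T\le Q^C2^{-(h+1)k}$, and $\delta(z)$ is $(Q^C,k)$-small for every $z\in I$.
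\end{proof}

We assume this conclusion for $Q=Q_0^{C_0+3}$ and for each $Q=(Q_s')^{C_2}$.

\subsection{}\label{cover}
We next choose separated centers for the phases. The choice of a radius at which a ball grows slowly is the one used for sparse covers of graphs \cite{AP}.

For each $1\le h\le3\ell+2$ take $\lceil M^{2\eta}\rceil$ independent random subsets of $\{1,\dots,M^3\}$, each containing every index independently with probability $2^{-h}$. We call these sets \emph{samples}. There are $\lessapprox M^{2\eta}$ of them.

For $j\in\Theta_k$ and $1\le s\le s_0+1$ put
\[
\Theta_s(j,k)=\{j'\in\Theta_k:\theta_j-\theta_{j'}\text{ is $(Q_s,k)$-small}\}.
\]
These sets grow as $k$ decreases. Hence the scales $k$ with $j\in\Theta_k$ split into $O_\eta(\ell)$ intervals on each of which all the numbers $\lfloor\log_2|\Theta_s(j,k)|\rfloor$ are constant. Let $[k^-,k^+]$ be one of these intervals. Since the sets have at most $M^3$ elements, some $s\le s_0$ satisfies $|\Theta_{s+1}(j,k^+)|\le M^\eta|\Theta_s(j,k^+)|$. Then
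\[
n_1:=|\Theta_{s+1}(j,k^-)|\le2M^\eta|\Theta_s(j,k^+)| .
\]
Take $h$ with $1/(4n_1)<2^{-h}\le1/(2n_1)$. With probability at least $M^{-\eta}/16$, a sample $\Sigma$ of density $2^{-h}$ meets $\Theta_{s+1}(j,k^-)$ in exactly one index $j^*$, and this index lies in $\Theta_s(j,k^+)$. So, outside an event of probability $O(1/M)$, such a sample exists for every $j$ and each of its intervals. Fix one, and call $\tau=\theta_{j^*}$ the \emph{center}. For all $k\in[k^-,k^+]$ we have $j^*\in\Sigma\cap\Theta_k$ and
\begin{gather}
\theta_j-\tau\text{ is $(Q_s,k)$-small},\label{near}\\
\theta_{j'}-\tau\text{ is not $(Q_s'',k)$-small for }j'\in\Sigma\cap\Theta_k,\ j'\neq j^*.\label{isol}
\end{gather}
Indeed, an index violating \eqref{isol} would lie in $\Theta_{s+1}(j,k^-)$.

The endpoints of all these intervals cut $[\ell^2,K]$ into at most $M^4$ atoms. Number the atoms consecutively, and let $J$ run over the unions of atoms whose numbers form a set $[t2^h,(t+1)2^h)$. Each scale lies in $O(\ell)$ sets $J$. Write each interval $[k^-,k^+]$ as a disjoint union of $O(\ell)$ sets $J$. For each of them we \emph{assign} $j$ to the pair $(\pi,\tau)$, where $\pi=(J,s,\Sigma)$. Let $\cF_\pi$ be the set of centers that occur with $\pi$. Three properties follow from the construction.
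\begin{itemize}
\item Each $j$ is assigned to $O_\eta(\ell^2)$ pairs, and to at most one pair with a given $\pi$. In particular at most $M^4$ pairs occur.
\item If $j\in\Theta_k$, then $j$ is assigned to exactly one pair with $k\in J$. If $j\notin\Theta_k$, it is assigned to none.
\item For each $k$ there are $\lessapprox M^{2\eta}$ triples $\pi$ with $k\in J$.
\end{itemize}

\subsection{}
We now verify hypotheses (a) and (b) of Theorem \ref{flat}. Put $\epsilon=M^{-4\eta}$.

\begin{lemma}\label{stable}
Outside an event of probability $\lessapprox M^{-\eta}$, one can remove $\lessapprox M^{19\eta}$ scales so that the following holds for every $\pi=(J,s,\Sigma)$. The remaining scales of $J$ form at most $M^{19\eta}$ classes that satisfy \textup{(a)} and \textup{(b)} with $Q=Q_s'$, $\cF=\cF_\pi$, $w_k=b_k$, $\lambda=2/M$, and $O(\epsilon)$ in place of $\epsilon$.
\end{lemma}

\begin{proof}
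Take the common refinement of the $\epsilon$-blocks for $g^\ell_k$ and for $g_k^{\ell+1}$. On each of its parts there is a fixed sequence $b^*$ with $\|b_k-b^*\|_{I_k}\le2\epsilon$, and so $\|b^*\|_{I_k}\le3$. This sequence is determined by the stopping interval $I^*$ at the top of the part.

For each $s$ and each sample $\Sigma$, apply the construction of \S\ref{greedy} again on $I^*$. Now take $\psi=b^*$, $\rho=\epsilon^2$, the integer $B$ attached to $Q=Q_s'$, and on $I_k$ the list
\[
e(P_j(n)+\gamma n),\qquad j\in\Sigma\cap\Theta_k,\quad\gamma\in\cR_{Q^d}.
\]
Write $h_k$ for the minimizer on $I_k$, and subdivide the part into the resulting $\epsilon$-blocks. By two applications of \eqref{blocks}, the expected total number of these blocks, over all $s$ and $\Sigma$, is $\lessapprox M^{2\eta}\epsilon^{-4}=M^{18\eta}$. We may thus assume that it is at most $M^{19\eta}$. Remove the top $B$ scales of every block. The classes for $\pi$ are the sets of remaining scales of $J$ that lie in one block for $(s,\Sigma)$.

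Fix a class, and let $\sigma$ be the top of its block. For all $k$ in the class, $I_k$ lies in the same window of $I_\sigma$. There $h_\sigma$ has constant coefficients, and these are $O(2^B/\epsilon)$ by \eqref{normal}. Let $U$ be a window of $I_k$, let $\tau\in\cF_\pi$ and let $\gamma\in\cR_{Q^d}$. On $U$, the inner product of $e_\tau e(\gamma\,\cdot)$ with any other member of the list is at most $Q^{-C'}$, where $C'$ is as large as we wish. For members with another index $j$ this follows from \eqref{weyl}, \eqref{isol} and the choice of $Q_s''$. For members with the same index it is a geometric sum.

This has two consequences. First, Bessel's inequality holds:
\[
\sum_{\tau\in\cF_\pi}\|\alpha_{\tau,U}[w]\|_2^2\le2\|w\|_U^2 .
\]
Second, the family $(\alpha_{\tau,U}[h_\sigma])_\tau$ is within $\epsilon$, in the norm on the left, of a family $(\alpha_\tau^0)_\tau$ formed from the coefficients of $h_\sigma$. This family does not depend on $k$ or $U$. Now write
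\[
b_k=(b_k-b^*)+(b^*-h_k)+(h_k-h_\sigma)+h_\sigma .
\]
Apply Bessel's inequality to the first and third terms. For the second term, \eqref{normal} gives $\E_U\sum_\tau\|\alpha_{\tau,U}[b^*-h_k]\|_2^2\le\rho\,\Phi(I_k)\le9\epsilon^2$. Therefore
\[
\E_U\sum_\tau\|\alpha_{\tau,U}[b_k]-\alpha_\tau^0\|_2^2\lesssim\epsilon^2 .
\]
Choose any $k'$ in the class and put $\alpha_\tau=\E_U\,\alpha_{\tau,U}[b_{k'}]$, the average being over the windows of $I_{k'}$. By convexity $\sum_\tau\|\alpha_\tau-\alpha_\tau^0\|_2^2\lesssim\epsilon^2$, which gives (a). Bessel's inequality gives $\|\alpha_\tau\|_2\lesssim1$. By \eqref{coef} and \eqref{bk}, $|\langle\alpha_\tau,e_\beta\rangle|=|\langle b_{k'},e_{\tau+\beta}\rangle_{I_{k'}}|\le2/M$, which gives (b).
\end{proof}

\subsection{}
The system $X$ has played no role in the choices made so far.

\begin{proof}[Proof of Proposition \ref{level}]
Fix $(X,\mu,T)$ and $\bff$. Let $\Omega_{j,k}$ be the closed $Q_0^{C_0}2^{-k}$-neighborhood of $\theta_{j,1}+\cR_{Q_0}$ in $\T$. Suppose that $\zeta$ lies in some $\Omega_{j,k}$ with $j\in\Theta_k$. Choose such a pair with $k$ maximal and then $j$ minimal, and put $\zeta$ in a set $S_j$. The Borel sets $S_j$ are disjoint. Since $\Theta_k$ and $\Omega_{j,k}$ grow as $k$ decreases,
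\begin{equation}\label{part}
\Omega_{j',k}\subset\bigcup_{j\in\Theta_k}(S_j\cap\Omega_{j,k})\qquad(j'\in\Theta_k).
\end{equation}
Let $f_{\pi,\tau}$ be the spectral projection of $f_1$ onto the union of the $S_j$ with $j$ assigned to $(\pi,\tau)$. Put $\bff_{\pi,\tau}=(f_{\pi,\tau},f_2,\dots,f_d)$. We have $\sum_\tau\|f_{\pi,\tau}\|_2^2\le1$ for each $\pi$, and $\sum_{\pi,\tau}\|f_{\pi,\tau}\|_2^2\lessapprox1$.

Let $j'\in\Theta_k$ and $\theta=\theta_{j'}$. We claim that
\begin{equation}\label{ident}
A_k(e_\theta;\Pi^{Q_0}_{\theta,k}\bff)=\sum_{\pi:\,k\in J}\ \sum_{\tau\in\cF_\pi}A_k(e_\theta;\Pi^{Q_0}_{\theta,k}\Pi^{Q_s'}_{\tau,k}\bff_{\pi,\tau}).
\end{equation}
Without the factors $\Pi^{Q_s'}_{\tau,k}$, this follows from \eqref{part}. Consider one pair $(\pi,\tau)$. If $\Omega_{j',k}$ meets no $S_j$ with $j$ assigned to it, then its term vanishes, with or without that factor. Otherwise \eqref{part} shows that $\Omega_{j',k}$ meets $\Omega_{j,k}$ for such a $j$. Then $\theta_1-\theta_{j,1}$ is $(Q_0^{C_0+3},k)$-small. By Lemma \ref{graph}, $\theta-\theta_j$ is $(Q_1,k)$-small, and by \eqref{near}, $\theta-\tau$ is $(2Q_s^2,k)$-small. Hence each multiplier of $\Pi^{Q_s'}_{\tau,k}$ equals $1$ on the support of the corresponding multiplier of $\Pi^{Q_0}_{\theta,k}$. This proves \eqref{ident}.

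Remove $\Pi^{Q_0}_{\theta,k}$ from the left side of \eqref{ident} by \eqref{maj2}, and from the right side by \eqref{maj1}. Multiply by $c_{k,j'}$ and sum over $j'$. We obtain
\[
A_k(b_k;\bff)=\sum_{\pi:\,k\in J}G_{\pi,k}+E_k,\qquad G_{\pi,k}=\sum_{\tau\in\cF_\pi}A_k(b_k;\Pi^{Q_s'}_{\tau,k}\bff_{\pi,\tau}),
\]
where $[\max_k|E_k|]\lesssim_\eta M^7Q_0^{-c}\le1/M$.

By \eqref{one} and \eqref{bk}, the scales of $\cK$ removed in Lemma \ref{stable} contribute $\lessapprox M^{19\eta-c}$ to the maximal function of $A_k(b_k;\bff)$. On the other scales of $\cK$ we apply Theorem \ref{flat} to each $G_{\pi,k}$. Its separation hypothesis follows from \eqref{isol} and Lemma \ref{graph}. Using the Cauchy--Schwarz inequality in $\pi$, we get
\begin{align*}
\Bigl[\max_k\Bigl|\sum_{\pi:\,k\in J}G_{\pi,k}\Bigr|^2\Bigr]&\lessapprox M^{2\eta}\sum_\pi\Bigl[\max_{k\in J}|G_{\pi,k}|^2\Bigr]\\
&\lessapprox M^{2\eta}\bigl(M^{19\eta-c}+M^{-8\eta}+M^4/Q_0\bigr).
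\end{align*}
The exponents $c$ here do not depend on $\eta$. Fixing $\eta$ small enough completes the proof.
\end{proof}

\section{Proof of Theorem \ref{flat}}\label{sflat}

\subsection{}
Fix $i$. For $\xi,v\in\R$, let $f_k^\xi(v)$ be the image of $f$ under the multiplier
\[
\chi\bigl(2^{ik}(\zeta-\xi)/L\bigr)\,e((\zeta-\xi)v).
\]
Its kernel is $n\mapsto e(-\xi n)L2^{-ik}\hat\chi(L2^{-ik}(n-v))$. Hence, for $u\in\Z$ and $|v|\lesssim2^{ik}$,
\begin{equation}\label{amp}
T^uf_k^\xi(v)=e(\xi u)f_k^\xi(v+u),\quad|f_k^\xi(v)|\lesssim L\cM f,\quad|\partial_vf_k^\xi(v)|\lesssim L^22^{-ik}\cM f .
\end{equation}
The next lemma is of a standard kind; compare \cite{KMT,KMSZ}.

\begin{lemma}\label{lep}
Fix an even integer $p$ and $r>2$. Let $|s|\lesssim1$, and let $\cR$ be $\{0\}$ or $\cR_Q$. Then, with $k\geq k_*(Q)$,
\[
\Bigl\|V^r\Bigl(\sum_{\beta\in\cR}f_k^{\xi+\beta}(s2^{ik})\Bigr)\Bigr\|_p\lessapprox\|f\|_p .
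\]
\end{lemma}

\begin{proof}
Adjoining a rotation, we assume $\xi=0$. We treat $\cR=\cR_Q$; the other case is the same, with ordinary transference in place of the Ionescu--Wainger theorem.

Put $m(\zeta)=\chi(\zeta/L)(e(s\zeta)-1)$. For any signs, a finite sum $\sum_k\pm m(2^{ik}\zeta)$ is $O(\log L)$. In H\"ormander's condition for its kernel, with increment $h$, the $k$th term contributes $O(\min(1,L|h|2^{-ik},2^{ik}/|h|))$. So the multiplier norm on $L^p(\R)$ is $O(\log L)$. By the Ionescu--Wainger theorem and Khinchin's inequality, the difference between our sequence and the one for $s=0$ has $L^p(\ell^2)$ norm $\lessapprox\|f\|_p$. We may therefore take $s=0$. Call the resulting operators $\Pi_k$.

For $k\le Q^2$, the Rademacher--Menshov inequality bounds $V^2(\Pi_kf)$ by the first term and $O(\log Q)$ square functions of differences $\Pi_{k'}f-\Pi_kf$ over disjoint intervals of scales. Each is estimated as above, because the corresponding signed sums on $\R$ satisfy Mikhlin's condition uniformly. For $k>Q^2$ put $W=Q!$. Then $\Pi_k=\Pi_k'\Pi_{Q^2}$, where $\Pi_k'$ has multiplier $\sum_{b\bmod W}\chi(2^{ik}(\zeta-b/W)/L)$. The $\Pi_k'$ are smooth ergodic averages for $T^W$, and $\|V^r(\Pi_k'g)\|_p\lesssim_{p,r}\|g\|_p$ by the variational ergodic theorem \cite{JKRW}. Apply this to $g=\Pi_{Q^2}f$.
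\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{flat}]
By monotone convergence we may assume that $J$ is finite. The proof has four steps.

(i) \emph{Reduction to periodic sequences.} Let $t$ run over the multiples of $2^{-B}$ in $[0,\kappa-2^{-B}]$, and let $U(k,t)$ be the window of $I_k$ containing $t2^k$. These windows tile $[0,N_k)$ up to $O(2^{k-B})$ points. If $f$ is the $i$th entry of $\bff_\tau$, put
\[
F_{i,\tau,k,t}(v)=\sum_{\beta\in\cR_Q}f_k^{\tau_i+\beta}(p_i^*t^i2^{ik})\,e(\beta v).
\]
This is a trigonometric polynomial in $v$ whose coefficients are functions of $x$. For $n\in U(k,t)$ we have $p_i(n)=p_i^*t^i2^{ik}+O(2^{ik-B})$. So, by \eqref{amp}, $T^{p_i(n)}$ applied to the $i$th entry of $\Pi^Q_{\tau,k}\bff_\tau$ equals
\[
e(\tau_ip_i(n))\,F_{i,\tau,k,t}(p_i(n))+O(Q^2L^22^{-B}\cM f).
\]
Using \eqref{coef}, we find that the sum in the theorem equals
\begin{equation}\label{model}
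\sum_\tau\E_t\,\Lambda\bigl(\alpha_{\tau,U(k,t)}[w_k];\bfF_{\tau,k,t}\bigr)(0)
\end{equation}
up to an error $O(Q^C2^{-B}\sum_\tau\cM f_{1,\tau}\prod_{i\geq2}\cM f_i)$, where $C$ does not depend on $C_1$. For $C_1$ large, this has $L^1$ norm $O(Q^{-2})$.

(ii) \emph{An exceptional set.} Fix $\vartheta>0$ and $r\in(2,3]$. Define $\mathcal V\geq0$ by
\[
\mathcal V^2=\E_t\sum_\tau\sum_{\beta\in\cR_Q}V^r\bigl(\widehat F_{1,\tau,k,t}(\beta)\bigr)^2,
\]
where all variations are taken over $k\in J$. The arcs around the points $\tau_1+\beta$ are disjoint for each $\tau$. Applying Lemma \ref{lep} to the spectral projections of $f_{1,\tau}$ onto these arcs gives
\begin{equation}\label{V}
\|\mathcal V\|_2^2\lessapprox\sum_\tau\|f_{1,\tau}\|_2^2 .
\end{equation}
For integers $|v|\le Q^{5d^2}$, \eqref{amp} shows that $F_{i,\tau,k,t}(v)$ differs from $e(-\tau_iv)T^vF_{i,\tau,k,t}(0)$ by $O(Q^C2^{-k}\cM f)$, which is summable in $k$. Apply Lemma \ref{lep} with $p$ large, and take a union bound over polynomially many parameters. We obtain a set $E$ with $\mu(E)\lesssim_{\vartheta,r}Q^{-2}$ outside which
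\begin{equation}\label{good}
V^r(F_{i,\tau,k,t}(v))\le Q^\vartheta\qquad\text{for all }i\geq2,\ \tau,\ t\text{ and }|v|\le Q^{5d^2}.
\end{equation}
We also arrange that, outside $E$, every Fourier coefficient of every $F_{i,\tau,k,t}$, $i\geq1$, has $r$-variation at most $Q^C$.

(iii) \emph{Replacing the weights by the $\alpha_\tau$.} Let $x\notin E$, and let $\alpha$ have frequencies in $\cR_{Q^d}$. The sequence $\alpha(n)\prod_{i\geq2}F_{i,\tau,k,t}(p_i(n))$ has frequencies in $\cR_{Q^{2d}}$. By the large sieve, its mean square is comparable to its mean square over $0\le n<2Q^{4d}$, and the same holds for $\alpha$. So \eqref{cs} and \eqref{good} give
\[
|\Lambda(\alpha;\bfF_{\tau,k,t})(0)|\lesssim Q^{d\vartheta}\|\alpha\|_2\|F_{1,\tau,k,t}\|_2 .
\]
By (a) and the Cauchy--Schwarz inequality, replacing $\alpha_{\tau,U(k,t)}[w_k]$ by $\alpha_\tau$ in \eqref{model} costs $O(Q^{d\vartheta}\epsilon\,\mathcal V(x))$. This bound is uniform in $k$ and in the class.

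(iv) \emph{One class.} Let $k$ run over one class, and put $G_k=\sum_\tau\E_t\Lambda(\alpha_\tau;\bfF_{\tau,k,t})(0)$. Let $H=\lceil2^{k_0}Q^{-C_2/2}\rceil$ and $\sigma_\tau=\sum_i\tau_i$. By \eqref{amp}, if $C_2$ is large, then for $0\le u<H$ the function $T^uG_k$ differs from
\[
\widetilde G_k(u)=\E_t\sum_\tau e(\sigma_\tau u)\,\Lambda(\alpha_\tau;\bfF_{\tau,k,t})(u)
\]
by at most a fixed function of $L^1$ norm $O(Q^{-2})$. Since $T$ preserves $\mu$,
\begin{equation}\label{shift}
\Bigl[\sup_k|G_k|^2\Bigr]\lesssim\int_{X\setminus E}\E_{0\le u<H}\sup_k|\widetilde G_k(u)|^2\,d\mu+\mu(E)+Q^{-2}.
\end{equation}

Fix $x\notin E$. There are at most $Q^C$ Fourier coefficients, each with $3$-variation at most $Q^C$. So we can select $n_0\le Q^C$ scales such that every $\widetilde G_k$ is uniformly within $Q^{-1}$ of $\widetilde G_{k'}$ for a selected $k'$. Here $C$ does not depend on $r$ or $\vartheta$. Number the selected scales $1,\dots,n_0$, and let all the $F_{i,\tau,k,t}$ be zero at number $0$. For each interval $I=(j2^h,(j+1)2^h]\subset(0,n_0]$, let $\Delta_IF_{i,\tau,t}$ be the increment over $I$. At a selected scale, $F_{i,\tau,k,t}$ is a sum of $O(\log Q)$ increments. By multilinearity, the supremum of $|\widetilde G_k(u)|^2$ over the selected scales is
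\[
\lessapprox\E_t\sum_{I_1,\dots,I_d}\Bigl|\sum_\tau e(\sigma_\tau u)\,\Lambda\bigl(\alpha_\tau;(\Delta_{I_i}F_{i,\tau,t})_i\bigr)(u)\Bigr|^2 .
\]
The frequencies in $u$ are the points $\sigma_\tau+\gamma$ with $\gamma\in\cR_{Q^d}$. By the hypothesis on $\cF$ they are $2/H$-separated. So, by the large sieve, the average of the last expression over $u$ is at most
\[
2\,\E_t\sum_\tau\sum_{I_1,\dots,I_d}\bigl\|\Lambda\bigl(\alpha_\tau;(\Delta_{I_i}F_{i,\tau,t})_i\bigr)\bigr\|_2^2=2\,\E_t\sum_\tau\E_\pm\|\Lambda(\alpha_\tau;\bfF^\pm_{\tau,t})\|_2^2 .
\]
Here $F^\pm_{i,\tau,t}=\sum_I\pm\Delta_IF_{i,\tau,t}$, with random signs that are independent for all $i$ and $I$. By (b) and Lemma \ref{single}(ii), this is
\[
\lesssim\lambda^c\,\E_t\sum_\tau\E_\pm\|F^\pm_{1,\tau,t}\|_2^2\prod_{i\geq2}\E_\pm\|F^\pm_{i,\tau,t}\|_{4d}^2 .
\]
For a scalar sequence $z$, H\"older's inequality gives $\sum_I|\Delta_Iz|^2\lessapprox n_0^{1-2/r}V^r(z)^2$. For $i=1$ we apply this to each Fourier coefficient. For $i\geq2$, the large sieve applied to $(F^\pm_{i,\tau,t})^{2d}$ lets us compute the $L^{4d}$ norm on $0\le v<2Q^{4d}$. There we use Khinchin's inequality and \eqref{good}. Altogether,
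\[
\E_{0\le u<H}\sup_k|\widetilde G_k(u)|^2\lessapprox\lambda^c\,Q^{2d\vartheta}n_0^{d(1-2/r)}\mathcal V(x)^2+Q^{-2}.
\]
Insert this in \eqref{shift}, sum over the $R\le Q$ classes, add the errors from (i) and (iii), and use \eqref{V}. Since $\vartheta$ and $r-2$ are arbitrarily small, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{major}}\label{smajor}

Estimates of this type underlie \cite{KMT,KMPWW}. We derive the form that we need from \eqref{mweyl} and Theorem \ref{flat}. Two lemmas first show that the widths of the arcs are unimportant.

\subsection{}
\begin{lemma}\label{top}
Let $i\le d$, let $|g_j|\le1$ for $j<i$, and suppose that $g_i$ has no spectrum within $QN^{-i}$ of $\cR_Q$, where $4\le Q\le N$. Then
\[
\Bigl\|\E_{0\le n<N}\prod_{j\le i}T^{p_j(n)}g_j\Bigr\|_2\lesssim Q^{-c}\|g_i\|_2 .
\]
\end{lemma}

\begin{proof}
By transference we work on $\Z$. Write the average as $\mathcal Lg_i$. By Weyl's inequality, $|\E_ne(\xi p_i(n))|\geq\delta$ only on a set of $\xi\in\T$ of measure $O(\delta^{-C}N^{-i})$. So this exponential sum has $L^s$ norm $O(N^{-i/s})$ for a large $s$. Since $|\mathcal Lg|\le\E_nT^{p_i(n)}|g|$, the Hausdorff--Young inequality gives
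\[
\|\mathcal Lg\|_q\lesssim N^{i(1/q-1/2)}\|g\|_2,\qquad1/q=1/2-1/s .
\]

Take a partition of unity $\psi_m(v)=\psi(N^{-i}v-m)$, $m\in\Z$, with $\psi$ a Schwartz function and $\hat\psi$ supported in $[-1,1]$. Then $\psi_mg_i$ satisfies the spectral hypothesis with $Q/2$. On $U_l=[lN^i,(l+1)N^i)$, the average depends only on the values of the functions on a bounded dilate $U_l^*$. Restrict the $g_j$, $j<i$, to $U_l^*$ and apply \eqref{mweyl} for $p_1,\dots,p_i$. With H\"older's inequality this gives
\[
\|\mathcal L(\psi_mg_i)\|_{\ell^1(U_l)}\lesssim Q^{-c}N^{i/2}\|\psi_mg_i\|_2 .
\]
Interpolation with the $\ell^q$ bound yields $\|\mathcal L(\psi_mg_i)\|_{\ell^2(U_l)}\lesssim Q^{-c}\|\psi_mg_i\|_2$. We use this for $|m-l|\le H$. The remaining $m$ contribute $O(H^{-1}\|g_i\|_{\ell^2(U_l^*)})$ together, by the decay of $\psi$. Summing squares in $l$ gives the bound $(HQ^{-c}+H^{-1})\|g_i\|_2$. Take $H=Q^{c/2}$.
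\end{proof}

\begin{lemma}\label{width}
Let $\bff$ be as in Theorem \ref{major}, and let $\beta\in(\cR_Q)^d$, $\delta\in\R^d$ and $L\le L'\le L^D$. Let $\bfg_k$ and $\bfg_k^0$ be obtained from $\bff$ by the multipliers
\[
\chi\bigl(2^{ik}(\zeta-\beta_i-\delta_i)/L'\bigr)\qquad\text{and}\qquad\chi\bigl(2^{ik}(\zeta-\beta_i)/L\bigr).
\]
Let $k$ run over the scales $k\geq k_*(Q)$ such that $|\delta_i|\le2^{-ik}$ for all $i$. If $C_0$ is large enough, independently of $D$, then
\[
\Bigl\|\sup_k|A_k(1;\bfg_k)-A_k(1;\bfg_k^0)|\Bigr\|_1\lesssim_DQ^{-3d}.
\]
\end{lemma}

\begin{proof}
Let $\vartheta\in(0,1/2]$ be a small constant. Put $L_i=L^{\vartheta^i}$ for $i\le d$, and $L_{d+1}=1$. Let $\mathbf h_k$ be obtained from $\bff$ by the multipliers $\chi(2^{ik}(\zeta-\beta_i)/L_i)$. Since $\bfg_k^0$ is a special case of $\bfg_k$, it suffices to compare $\bfg_k$ with $\mathbf h_k$. We drop $k$ from the notation for their entries. The difference of the two averages is the sum over $i$ of
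\[
E_{i,k}=A_k(1;g_1,\dots,g_{i-1},g_i-h_i,h_{i+1},\dots,h_d).
\]

Assume first that $|f_1|\le1$, so that all entries are $O(1)$. By the kernel formula preceding \eqref{amp}, the product $\prod_{j>i}T^{p_j(n)}h_j(x)$ is the product of two factors. One is $e(\sum_{j>i}\beta_jp_j(n))$. The other is bounded and has increments $O(L_{i+1}2^{-k})$ in $n$, uniformly in $x$. Expand the first factor into at most $Q^d$ characters $e(\gamma n)$, $\gamma\in\cR_{Q^d}$, and sum by parts. This gives
\[
\|E_{i,k}\|_2\lesssim Q^dL_{i+1}\max_{\gamma,\ N\le N_k}\Bigl\|2^{-k}\sum_{n<N}e(\gamma n)\prod_{j<i}T^{p_j(n)}g_j\cdot T^{p_i(n)}(g_i-h_i)\Bigr\|_2 .
\]
Absorb $e(\gamma n)$ in the first function by adjoining a rational rotation. The spectrum of the $i$th function then lies at distance between $L_i2^{-ik}/2$ and $2L'2^{-ik}$ from a rational with denominator $O(Q^{d+1})$. If $N\geq2^kL_i^{-1/(2d)}$, Lemma \ref{top} applies with $L_i^{1/3}$ in place of $Q$. For smaller $N$ we use the triangle inequality. In both cases
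\[
\|E_{i,k}\|_2\lesssim Q^dL_{i+1}L_i^{-c}\|g_i-h_i\|_2 .
\]
Each $\zeta$ lies in the support of the multiplier of $g_i-h_i$ for $O(\log L')$ values of $k$. Taking $\vartheta\le c/2$ and summing squares in $k$, we get $\|\sup_k|E_{i,k}|\|_2\lesssim Q^dL^{-c'}\log L'$ for a constant $c'>0$.

For general $f_1$, split it at height $L^{c'/2}$. The bounded part is covered by the last estimate. The other part $f_1'$ has $\|f_1'\|_{3/2}\le L^{-c'/6}$, and its contribution is $O(\cM\cM f_1')$ pointwise. Since $L=Q^{C_0}$, the lemma follows.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{major}]
Adjoining a rotation, we assume $\theta=0$. Replacing one function at a time, and using \eqref{mweyl} and the Ionescu--Wainger theorem, we have for each $k\geq k_*(Q)$
\begin{equation}\label{ss}
\|A_k(1;\bfg)-A_k(1;\Pi^Q_{0,k}\bfg)\|_1\lesssim Q^{-c}\|g_1\|_2\prod_{i\geq2}\|g_i\|_{4d}.
\end{equation}

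We prove \eqref{maj1} first. Let $Q''$ be a large fixed power of $Q'$. We divide the scales into three ranges. Theorem \ref{flat} will be used with $Q'$ in place of $Q$, and with $\cF=\{\tau\}$, $I_k=[0,2^k)$, $w_k=1$ and $R=1$. We may restrict attention to finitely many scales, since the bounds are uniform.

(i) Consider the scales at which $\tau$ is not $(Q'',k)$-small. For some $i$, the $i$th multipliers of $\Pi^Q_{0,k}$ and $\Pi^{Q'}_{\tau,k}$ have disjoint supports. So the second average in \eqref{maj1} vanishes. By \eqref{weyl}, $\|\alpha_{\tau,U}[1]\|_2\le1/Q'$ for all windows $U$. Theorem \ref{flat} with $\alpha_\tau=0$ therefore bounds the first average.

(ii) Let $k_1$ be the largest of the other scales, if there are any. The $O(\log Q'')$ scales with $k_1-2\log_2Q''<k\le k_1$ are handled one at a time, by \eqref{ss} and the Ionescu--Wainger theorem.

(iii) Write $\tau=\beta^0+\delta$, where $\beta^0$ is rational with common denominator at most $Q''$ and $|\delta_i|\le Q''2^{-ik_1}$. At all remaining scales $|\delta_i|\le2^{-ik}/Q''$. Let $\alpha_\tau$ be the orthogonal projection of $\overline{e_{\beta^0}}$ onto the frequencies in $\cR_{(Q')^d}$. Then (a) holds with $\epsilon=1/Q'$. For $\beta\in(\cR_{Q'})^d$ we have $|\langle\alpha_\tau,e_\beta\rangle|=|\E_ne_{\beta^0+\beta}(n)|$. By \eqref{weyl} with $k\to\infty$, this is at most $Q^{-c}$ unless all the $\beta_i^0+\beta_i$ lie in $\cR_Q$.

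Put $k'=\lfloor k_*(Q')/2\rfloor$ and write $f_i=f_i'+f_i''$, where $\bff'=\Pi^Q_{0,k'}\bff$. By the Ionescu--Wainger theorem, both parts satisfy the size hypotheses of Theorem \ref{flat}. Consider the arc of $\Pi^{Q'}_{\tau,k}$ centered at $\tau_i+\beta_i$. On it, the $i$th multiplier of $\Pi^Q_{0,k'}$ is $1$ if $\beta_i^0+\beta_i\in\cR_Q$, and is $0$ otherwise.

Expand $A_k(1;\Pi^{Q'}_{\tau,k}\bff)$ into $2^d$ terms. Every term containing some $f_i''$ satisfies (b) with $\lambda=Q^{-c}$, and is bounded by Theorem \ref{flat}. The remaining term is $A_k(1;\Pi^{Q'}_{\tau,k}\bff')$. It is the sum of the averages $A_k(1;\bfg_k)$ of Lemma \ref{width}, with $L'=(Q')^{C_0}$, over all $\beta$ in $\prod_i(\cR_Q\cap(\beta_i^0+\cR_{Q'}))$. The second average in \eqref{maj1} is the sum of the corresponding $A_k(1;\bfg_k^0)$. There are at most $Q^{2d}$ such $\beta$, so Lemma \ref{width} completes the proof of \eqref{maj1}.

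To prove \eqref{maj2}, put $Q_{(j)}=Q^{2^j}$ and $\Pi_k^{(j)}=\Pi^{Q_{(j)}}_{0,k}$. Then $\Pi_k^{(j)}\Pi_k^{(j+1)}=\Pi_k^{(j)}$. By \eqref{maj1} with $\tau=0$ and $D=2$,
\[
\Bigl[\sup_{k\geq k_*(Q_{(j+1)})}\bigl|A_k(1;\Pi_k^{(j+1)}\bff)-A_k(1;\Pi_k^{(j)}\bff)\bigr|\Bigr]\lesssim Q_{(j)}^{-c}.
\]
Let $j(k)$ be the largest $j$ with $k\geq k_*(Q_{(j)})$. Summing in $j$, we may replace $\Pi_k^{(0)}$ by $\Pi_k^{(j(k))}$ at a cost $O(Q^{-c})$. Each value of $j(k)$ is taken at $O(k_*(Q_{(j)}))$ scales. So \eqref{ss} gives
\[
\sum_k\bigl\|A_k(1;\bff)-A_k(1;\Pi_k^{(j(k))}\bff)\bigr\|_1\lesssim\sum_{j\geq0}k_*(Q_{(j)})\,Q_{(j)}^{-c}\lesssim Q^{-c/2}.
\]
This proves \eqref{maj2}.
\end{proof}

\end{document}
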